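# RC-positive Kähler manifolds have finite fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact Kähler manifold whose cotangent bundle is not pseudoeffective has finite fundamental group. This applies whenever the tangent bundle is RC-positive. Hence every harmonic map from such a manifold, with any Riemannian metric, to a complete manifold of non-positive sectional curvature is constant. The proof gives a sharp curvature bound for the volume of the universal cover. We also show that every finite group occurs, and that both finiteness and rigidity fail without the Kähler hypothesis. The last result answers a question of Wang and Yang.

## 1. Introduction

All manifolds are connected, and $TM$ denotes the holomorphic tangent bundle.

Let $(E,h)$ be a Hermitian holomorphic vector bundle over a compact complex manifold $Y$, with Chern curvature $R$. It is *RC-positive* if for every $y\in Y$ and every nonzero $v\in E_y$ there is $u\in T_yY$ with $R(u,\bar u,v,\bar v)>0$. It is *uniformly RC-positive* if at each point $u$ can be chosen independently of $v$.

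Let $P(E)$ be the bundle of lines in $E$. We call $E^*$ *pseudoeffective* if $\mathcal O_{P(E)}(1)$ is pseudoeffective. Yang [Y2] proved that a line bundle on a compact complex manifold is not pseudoeffective if and only if its dual has an RC-positive metric. Writing $dd^c=i\partial\bar\partial$, we see that $E^*$ is not pseudoeffective exactly when the following holds.

> **(P)** There is a smooth function $F:E\setminus 0\to(0,\infty)$ with $F(\lambda v)=|\lambda|^2F(v)$ such that $dd^c\log F$ has a negative eigenvalue at every point.

If $h$ is RC-positive, then $F=|v|_h^2$ satisfies (P). Thus

$$TM\text{ uniformly RC-positive}\ \Longrightarrow\ TM\text{ RC-positive}\ \Longrightarrow\ T^*M\text{ not pseudoeffective}.$$

### Previous results

Let $M$ be a compact Kähler manifold.

* Wang and Yang [WY, Theorem 1.3] proved that if $M$ has uniformly RC-positive curvature, then every harmonic map from $M$ to a manifold of non-positive *complex* sectional curvature is constant.
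* Yang [Y1, Theorem 1.13] weakened the hypothesis on $M$ to "$T^*M$ is not pseudoeffective". For targets of non-positive *Riemannian* sectional curvature he obtained constancy only for *pluriharmonic* maps [Y1, Theorem 1.10].
* Uniform RC-positivity of $TM$ implies rational connectedness, and hence simple connectedness ([Y3]; see [Wu] for an extension). Qing, Sun and Zhou [QSZ] proved that it is equivalent to rational connectedness.
* RC-positivity is much weaker, since it holds for K3 surfaces [QSZ, CW]. The computation in [QSZ] applies to all smooth projective hypersurfaces of dimension at least two, including those of general type. So results on fundamental groups of rationally connected manifolds, or of manifolds special in Campana's sense, do not cover this class.
* If $T^*M$ is not pseudoeffective, then every finite-dimensional linear representation of $\pi_1(M)$ has finite image, by Brunebarbe, Klingler and Totaro [BKT]. This property does not force finiteness: Hu and Wu [HW] construct projective surfaces with infinite fundamental group and no nontrivial finite covers. The criterion of Brunebarbe and Campana [BC] for simple connectedness uses the symmetric powers of all the bundles $\Lambda^pT^*M$.

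### New results

**Theorem A.** *Let $M$ be a compact Kähler manifold such that $T^*M$ is not pseudoeffective; for example, let $TM$ be RC-positive. Then:*

1. *$\pi_1(M)$ is finite.*
2. *Let $N$ be a complete Riemannian manifold of non-positive sectional curvature. If $f:M\to N$ is harmonic for some Riemannian metric on $M$, or Hermitian harmonic for some Hermitian metric on $M$, then $f$ is constant.*

Here *Hermitian harmonic* means $h^{\alpha\bar\beta}(f^i_{\alpha\bar\beta}+\Gamma^i_{jk}f^j_\alpha f^k_{\bar\beta})=0$. Compared with [WY, Y1], part 2 needs neither complex sectional curvature nor pluriharmonicity, and the metric on $M$ is arbitrary. It does use completeness of $N$, which the Bochner arguments of those papers do not need.

Part 1 says that an infinite fundamental group forces $T^*M$ to be pseudoeffective. This is the numerical version of Esnault's question whether it forces a nonzero symmetric differential (see [BKT]). We do not produce such a differential.

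Finiteness has a sharp quantitative form. Suppose the base of $(E,h)$ has a Kähler form $\omega=i\sum g_{j\bar k}dz^j\wedge d\bar z^k$. We use the following notation.

* $dV=\omega^n/n!$ in dimension $n$.
* $R_v$ is the Hermitian form $u\mapsto R(u,\bar u,v,\bar v)$, viewed as an endomorphism by means of $(g_{j\bar k})$.
* $d\mu=\prod_a i\,dv^a\wedge d\bar v^a$ in unitary coordinates on a fibre of $E$.
* $\det_+A=\det A$ if $A\ge0$, and $\det_+A=0$ otherwise.

**Theorem B.** *Let $(M^n,\omega)$ be as in Theorem A, and let $h$ be any Hermitian metric on $TM$. Then*

$$|\pi_1(M)|\operatorname{Vol}(M)\le\frac1{\operatorname{Vol}(M)}\int_M\int_{T_xM}{\det}_+(2I-R_v)\,d\mu(v)\,dV(x).\tag{1}$$

*Equality holds for $\mathbb P^n$ when $\omega$ and $h$ are the Fubini–Study metric.*

*In particular, let $\kappa>0$ and $\Lambda\geq0$. If, for all $v$, the largest eigenvalue of $R_v$ is at least $\kappa|v|^2$ and $\operatorname{tr}R_v\ge-n\Lambda|v|^2$, then*

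$$|\pi_1(M)|\operatorname{Vol}(M)\le\frac1{n!}\left(\frac{8\pi(\kappa+\Lambda)}{\kappa^2}\right)^n.\tag{2}$$

Both theorems come from applying the following weak Lefschetz theorem to the diagonal of $M\times M$.

**Theorem C.** *Let $(X,\omega)$ be a compact Kähler manifold, and let $Y\subset X$ be a compact complex submanifold with $0<\dim Y<\dim X$ and normal bundle $E$. Suppose $E^*$ is not pseudoeffective. Then the image of $\pi_1(Y)$ has finite index $d$ in $\pi_1(X)$. Moreover, for every Hermitian metric $h$ on $E$,*

$$d\cdot\operatorname{Vol}(X)\le\int_Y\int_{E_y}{\det}_+(I-R_v)\,d\mu(v)\,dV(y),\tag{3}$$

*where $Y$ carries the form $\omega|_Y$.*

The last two results show that "finite" cannot be improved in Theorem A, and that "Kähler" cannot be dropped.

**Theorem D.** *Every finite group is the fundamental group of a projective manifold with an RC-positive Kähler metric. Hence the fundamental groups of compact RC-positive Kähler manifolds are exactly the finite groups.*

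**Theorem E.** *Let $N$ be a closed oriented anti-self-dual four-manifold, for example a flat torus or a hyperbolic manifold. The natural Hermitian metric on its twistor space $Z$ is uniformly RC-positive, and the projection $Z\to N$ is both harmonic and Hermitian harmonic.*

Question 1.9 of [WY] asks whether a compact Hermitian manifold with (uniformly) RC-positive curvature can have a non-constant (Hermitian) harmonic map to a manifold of non-positive (complex) sectional curvature. By Theorem E the answer is yes, in every variant.

### Sources of the method

Weak Lefschetz theorems go back to Nori [No]. For projective $X$, Napier and Ramachandran [NR] proved finiteness of the index when line bundles have finite-dimensional spaces of formal sections along $Y$. For projective manifolds, the finiteness assertions in Theorems A and C can also be deduced from their theorem, although I have not found the application to the diagonal in the literature.

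Their proof uses $L^2$ sections of a positive line bundle on a covering, and a general Kähler manifold has no such bundle. We keep their covering and replace sections by plurisubharmonic envelopes. This handles all compact Kähler manifolds. It also yields the index bound (3), of the kind asked for in the introduction of [NR].

Estimating the Monge–Ampère mass of an envelope on its contact set is an idea from the compact theory; see Berman and Demailly [BD]. The barrier in Section 3 is a pseudoconcavity argument in the style of Andreotti. Section 5 combines the Godeaux–Serre construction with the Gauss equation, which is used as in [QSZ].

## 2. A volume bound for coverings

Let $\omega$ be a Kähler form on a manifold of dimension $m$, not necessarily compact. A function is *$\omega$-psh* if its sum with each local potential of $\omega$ is plurisubharmonic. For a locally bounded $\omega$-psh function $u$, let $\operatorname{MA}(u)=(\omega+dd^cu)^m$ be its Bedford–Taylor measure.

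For a real $(1,1)$-form $\alpha$, put $\alpha_+^m=\alpha^m$ at points where $\alpha\ge0$, and $\alpha_+^m=0$ elsewhere. This depends continuously on $\alpha$.

We use three standard facts [BT, GZ]. In the first two, $u$ and $v$ are locally bounded and $\omega$-psh.

**(F1)** If $q$ is $C^2$ and $u-q$ has a local maximum at $x$, then $\omega+dd^cq\ge0$ at $x$. This follows from the sub-mean value inequality on complex lines.

**(F2)** (Demailly's inequality.)
$$\operatorname{MA}(\max(u,v))\ge\mathbf 1_{\{u\ge v\}}\operatorname{MA}(u)+\mathbf 1_{\{u<v\}}\operatorname{MA}(v).$$

**(F3)** If $g$ is bounded and continuous, then $w=\sup\{u:\ u\text{ is }\omega\text{-psh},\ u\le g\}$ is bounded and $\omega$-psh, and $\operatorname{MA}(w)=0$ on the open set $\{w<g\}$.

We recall why (F3) needs no compactness. The upper semicontinuous regularization of $w$ is a competitor, so it equals $w$. Near a point where $w<g$, choose a small ball $B$ and a potential $q$ of $\omega$ with $\sup_{\bar B}(w+q)<\inf_{\bar B}(g+q)$. Balayage [BT, Proposition 9.1] gives an $\omega$-psh function $\hat w\ge w$ that equals $w$ outside $B$ and has $\operatorname{MA}(\hat w)=0$ on $B$. By the maximum principle $\hat w\le g$, so $\hat w=w$.

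For the rest of this section, $X'\to X$ is a connected covering, possibly infinite, of a compact Kähler manifold $(X^m,\omega)$. The pullback of $\omega$ is again written $\omega$.

**Lemma 2.1.** *There is a smooth proper function $\rho:X'\to[0,\infty)$ with $dd^c\rho\le\omega$.*

*Proof.* Cover $X$ by finitely many coordinate balls of intrinsic diameter at most $D$, and take a subordinate partition of unity. Lift these to balls $B_\nu\subset X'$ and functions $\theta_\nu$. Fix $o\in X'$ and points $x_\nu\in B_\nu$, and put
$$\rho_0=\sum_\nu\operatorname{dist}(o,x_\nu)\,\theta_\nu.$$
Then $|\rho_0-\operatorname{dist}(o,\cdot)|\le D$. Since $X'$ is complete, $\rho_0$ is proper. Since $\sum\theta_\nu=1$,
$$dd^c\rho_0(x)=\sum_\nu\big(\operatorname{dist}(o,x_\nu)-\operatorname{dist}(o,x)\big)\,dd^c\theta_\nu(x).$$
This is uniformly bounded, so a small positive multiple of $\rho_0$ works. ∎

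**Proposition 2.2.** *Let $U\subset X'$ be a nonempty open set, let $\varphi:U\to[0,\infty)$ be smooth and proper, and let $K\subset U$ be compact. Assume:*

> $(*)$ *Every bounded $\omega$-psh function $u$ on $X'$ with $u\le\varphi$ on $U$ satisfies $u<\varphi$ on $U\setminus K$.*

*Then*
$$\int_{X'}\omega^m\le\int_K(\omega+dd^c\varphi)_+^m.$$
*In particular, the covering is finite.*

*Proof.* For $j\geq1$, let $g_j=\min(\varphi-j,0)$ on $U$ and $g_j=0$ outside $U$. This function is continuous because $\varphi$ is proper. Let $w_j$ be its envelope, as in (F3). Then $-j\le w_j\le0$, and $w_j$ decreases with $j$.

On a connected manifold, a decreasing limit of $\omega$-psh functions is either locally integrable or identically $-\infty$. Since $w_j\le\varphi-j$ on the open set $U$, we get
$$w_j\downarrow-\infty\quad\text{at every point of }X'.\tag{4}$$

*Step 1: an upper bound for the mass of $w_j$.* By (F3), the restriction of $\operatorname{MA}(w_j)$ to $\{w_j<0\}$ is carried by
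$$S_j=\{x\in U:\ w_j(x)+j=\varphi(x)\}.$$
By $(*)$, $S_j\subset K$. By (F1), $\omega+dd^c\varphi\ge0$ at each point of $S_j$. So for every $\eta>0$, the function $\varphi$ is $(1+\eta)\omega$-psh on a neighbourhood of $S_j$.

On that neighbourhood apply (F2), for the form $(1+\eta)\omega$, to $u=w_j+j$ and $v=\varphi$. Here $\max(u,v)=\varphi$ and $\{u\geq v\}=S_j$. Therefore
$$\mathbf 1_{S_j}\operatorname{MA}(w_j)\le\mathbf 1_{S_j}\big((1+\eta)\omega+dd^cw_j\big)^m\le\mathbf 1_{S_j}\big((1+\eta)\omega+dd^c\varphi\big)^m.$$
Integrating and letting $\eta\to0$ gives
$$\int_{\{w_j<0\}}\operatorname{MA}(w_j)\le\int_K(\omega+dd^c\varphi)_+^m.\tag{5}$$

*Step 2: a lower bound.* Fix $0<\delta<1$ and put $\psi=-\delta\rho$, with $\rho$ from Lemma 2.1. Then $\psi\le0$ and $\omega+dd^c\psi\ge(1-\delta)\omega$.

The open set $D_j=\{w_j<\psi\}$ is contained in $\{w_j<0\}$. It is also contained in $\{\rho<j/\delta\}$, so it is relatively compact.

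Let $\hat w=\max(w_j,\psi)$, which equals $w_j$ outside $D_j$. We have
$$\operatorname{MA}(\hat w)-\operatorname{MA}(w_j)=dd^c\Big((\hat w-w_j)\sum_{k=0}^{m-1}(\omega+dd^c\hat w)^k\wedge(\omega+dd^cw_j)^{m-1-k}\Big).$$
The current in parentheses has compact support, so the left side has integral zero. By (F2), the left side is at least $\mathbf 1_{D_j}(\operatorname{MA}(\psi)-\operatorname{MA}(w_j))$. Together with (5), this gives
$$(1-\delta)^m\int_{D_j}\omega^m\le\int_{D_j}\operatorname{MA}(\psi)\le\int_{D_j}\operatorname{MA}(w_j)\le\int_K(\omega+dd^c\varphi)_+^m.$$
By (4), the sets $D_j$ increase to $X'$. Let $j\to\infty$, and then $\delta\to0$. ∎

## 3. Proof of Theorem C

Let $m=\dim X$. Let $X'\to X$ be the connected covering that corresponds to the image of $\pi_1(Y)$. Its degree is $d\le\infty$. The inclusion of $Y$ lifts to an embedding $Y\subset X'$ with the same normal bundle $p:E\to Y$. On the total space of $E$, put
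$$G(v)=|v|_h^2,\qquad \omega_0=p^*(\omega|_Y).$$

### Step 1: rescaling a tubular neighbourhood

Identify $E$, as a smooth complex vector bundle, with the orthogonal complement of $TY$. Put $e_\varepsilon(v)=\exp(\varepsilon v)\in X'$. Given a compact subset of $E$, for small $\varepsilon$ the map $e_\varepsilon$ is a diffeomorphism from a neighbourhood of it onto an open subset of $X'$. Let $J_\varepsilon$ and $\omega_\varepsilon$ be the pullbacks of the complex structure and the Kähler form. Let $J_0$ be the complex structure of $E$.

We claim that, as $\varepsilon\to0$,
$$J_\varepsilon\to J_0\quad\text{and}\quad\omega_\varepsilon\to\omega_0\quad\text{in }C^\infty\text{ on compact subsets of }E.\tag{6}$$

Take local holomorphic coordinates $(z,w)$ on $X'$ with $Y=\{w=0\}$. They induce holomorphic coordinates $(z,\xi)$ on $E$. In these coordinates the normal exponential map is $(a(z,\xi),b(z,\xi))$, where
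$$a(z,0)=z,\qquad b(z,0)=0,\qquad d_\xi b(z,0)=\mathrm{id}.$$
The functions $\big(a(z,\varepsilon\xi),\,\varepsilon^{-1}b(z,\varepsilon\xi)\big)$ are $J_\varepsilon$-holomorphic coordinates. By Taylor's formula they converge to $(z,\xi)$ in $C^\infty_{\rm loc}$. This proves the first limit. The second holds because $e_\varepsilon\to p$ in $C^\infty_{\rm loc}$.

Write $\partial_\varepsilon$ and $dd^c_\varepsilon$ for the operators of $J_\varepsilon$. By (6), $\partial_\varepsilon q\to\partial q$ and $dd^c_\varepsilon q\to dd^cq$ locally uniformly, for any fixed smooth function $q$ on an open subset of $E$.

### Step 2: choice of constants

Take $F$ as in (P), and extend it by $0$ on the zero section. After multiplying $F$ by a constant, we have $G\le F\le CG$ for some $C\geq1$. Put $\tau=\log F$.

The form $dd^c\tau$ is pulled back from a form on $P(E)$ that has a negative eigenvalue everywhere. The form $\omega_0$ is also pulled back from $P(E)$. Since $\partial\tau$ takes the value $1$ on the Euler vector field, $\ker\partial\tau$ projects isomorphically onto the tangent space of $P(E)$. By compactness of $P(E)$, there is therefore $A>0$ such that, at every point of $E\setminus0$, the form $\omega_0+A\,dd^c\tau$ is negative on some vector of $\ker\partial\tau$.

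Choose $T\geq1$ so large that
$$1+A\log(4CT)<T,\tag{7}$$
and put $L=4CT$. These constants do not depend on $\varepsilon$.

For small $\varepsilon$, we use $e_\varepsilon$ to identify a neighbourhood of $\{F\le L\}$ with an open subset of $X'$. By (6) and compactness, for all sufficiently small $\varepsilon$, every point of $\{1\le F\le L\}$ has a $J_\varepsilon$-$(1,0)$-vector $\zeta$ with
$$\partial_\varepsilon\tau(\zeta)=0,\qquad(\omega_\varepsilon+A\,dd^c_\varepsilon\tau)(\zeta,\bar\zeta)<0.\tag{8}$$
Here real $(1,1)$-forms are regarded as Hermitian forms.

### Step 3: verification of $(*)$

Choose a smooth strictly increasing function $\chi:[0,2T)\to[0,\infty)$ with $\chi(t)=t$ for $t\le T$ and $\chi(t)\to\infty$ as $t\to2T$. Set
$$U=\{G<2T\},\qquad K=\{G\le T\},\qquad\varphi=\chi(G).$$
Then $U\subset\{F<L/2\}$, and $\varphi$ is smooth and proper on $U$.

Let $u$ be a bounded $\omega$-psh function on $X'$ with $u\le\varphi$ on $U$. On $\{1\le F<L\}$ consider the barrier
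$$\beta(\tau)=A\big(\tau-\log(1-e^\tau/L)\big).$$
It satisfies $\beta(0)\geq0$ and $\beta'\ge A$, and $\beta\to\infty$ as $F\to L$.

For $\zeta$ as in (8) we have $dd^c_\varepsilon\tau(\zeta,\bar\zeta)<0$. The term involving $\beta''$ vanishes on $\zeta$, so
$$(\omega_\varepsilon+dd^c_\varepsilon\beta(\tau))(\zeta,\bar\zeta)=(\omega_\varepsilon+\beta'(\tau)\,dd^c_\varepsilon\tau)(\zeta,\bar\zeta)<0.$$
By (F1), $u-\beta(\tau)$ has no local maximum in $\{1<F<L\}$. This function is upper semicontinuous and tends to $-\infty$ as $F\to L$. So its maximum over $\{1\le F<L\}$ is attained on $\{F=1\}$. On that set $u\le\varphi=G\le1$. Hence
$$u\le1+\beta(\tau)\quad\text{on }\{1\le F<L\}.$$

On $U\setminus K$ we have $1<F<L/2$, and so $\beta(\tau)\le A\log L$. By (7),
$$u\le1+A\log L<T<\varphi\quad\text{on }U\setminus K.$$
This proves $(*)$.

### Step 4: conclusion

Proposition 2.2 gives, for all small $\varepsilon$,
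$$d\int_X\omega^m\le\int_{\{G\le T\}}(\omega_\varepsilon+dd^c_\varepsilon G)_+^m<\infty.$$
So $d$ is finite. By (6), the integrand converges uniformly to $(\omega_0+dd^cG)_+^m$ as $\varepsilon\to0$.

Fix $y\in Y$, and choose a holomorphic frame of $E$ in which $h(y)=I$ and $dh(y)=0$. At a point $v\in E_y$,
$$\omega_0+dd^cG=i\sum_{j,k}\big(g_{j\bar k}-R(\partial_j,\bar\partial_k,v,\bar v)\big)\,dz^j\wedge d\bar z^k+i\sum_a d\xi^a\wedge d\bar\xi^a.$$
Thus $(\omega_0+dd^cG)_+^m/m!=\det_+(I-R_v)\,d\mu\,dV$. This density is non-negative, so we may enlarge the domain of integration to all of $E$. This gives (3). ∎

## 4. Proofs of Theorems A and B

**Finiteness and inequality (1).** Apply Theorem C to $X=M\times M$ with the product Kähler form, taking $Y$ to be the diagonal. The normal bundle is $TM$, the induced Kähler form on $Y\cong M$ is $2\omega$, and $\operatorname{Vol}(X)=\operatorname{Vol}(M)^2$.

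Put $\Gamma=\pi_1(M)$. The image of $\pi_1(Y)$ is the diagonal subgroup of $\Gamma\times\Gamma$, whose index is $|\Gamma|$. So $\Gamma$ is finite. Expressed in terms of $\omega$, the density in (3) is
$${\det}_+\big(I-\tfrac12R_v\big)\,2^n\,d\mu\,dV={\det}_+(2I-R_v)\,d\mu\,dV.$$
This proves (1).

**Harmonic maps.** Lift $f$ to a map $\tilde f:\tilde M\to\tilde N$ of universal covers. We have just shown that $\tilde M$ is compact. Fix $x_0\in\tilde M$. Since $\tilde N$ is a Cartan–Hadamard manifold, $q=\operatorname{dist}(\tilde f(x_0),\cdot)^2$ is smooth and convex.

Let $\mathcal L$ be the Laplace–Beltrami operator in the harmonic case, and $h^{\alpha\bar\beta}\partial_\alpha\partial_{\bar\beta}$ in the Hermitian harmonic case. By the chain rule and the equation for $f$, the function $\mathcal L(q\circ\tilde f)$ is the corresponding trace of $\operatorname{Hess}q(d\tilde f,d\tilde f)$. It is therefore non-negative. By the strong maximum principle, $q\circ\tilde f$ is constant. It vanishes at $x_0$, so $f$ is constant.

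**Inequality (2).** The ball $\{|v|^2\le t\}$ in $T_xM$ has $\mu$-measure $(2\pi t)^n/n!$. Under the stated curvature bounds, $2I-R_v\ge0$ forces $|v|^2\le2/\kappa$. The arithmetic–geometric mean inequality then gives $\det_+(2I-R_v)\le(2+2\Lambda/\kappa)^n$. Substituting in (1) gives (2).

**Equality for $\mathbb P^n$.** Take $\omega=dd^c\log(1+|z|^2)$, and let $h$ be the associated metric. With $t=|v|^2$, the eigenvalues of $R_v$ are $2t,t,\dots,t$. The right side of (1) is
$$\frac{(2\pi)^n}{(n-1)!}\int_0^1(2-2t)(2t-t^2)^{n-1}\,dt=\frac{(2\pi)^n}{n!}=\operatorname{Vol}(\mathbb P^n).$$
This completes the proofs. ∎

## 5. Proof of Theorem D

**Lemma 5.1.** *For each prime $p$ there is a simply connected projective manifold $Z$ with an RC-positive Kähler metric on which $\mathbb Z/p$ acts freely by holomorphic isometries.*

*Proof.* Let a generator of $\mathbb Z/p$ act diagonally on $\mathbb C^{2p}$, with each $p$-th root of unity occurring twice as an eigenvalue. The group then acts isometrically on $P=(\mathbb P^{2p-1})^4$ with the product Fubini–Study metric. Write
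$$\dim P=8p-4=10+e,\qquad e\ge2.$$
The fixed locus has dimension $4$, and the action is free on its complement $P^\circ$.

Let $H$ be a very ample line bundle on the projective variety $Q=P/(\mathbb Z/p)$. Let $W$ be the pullback to $P$ of $H^0(Q,H^2)$. It is a base-point-free space of invariant sections of an ample line bundle. It generates $2$-jets at every point of $P^\circ$, because $P\to Q$ is étale there and products of two sections of $H$ generate $2$-jets at smooth points of $Q$.

For general $s=(s_1,\dots,s_5)\in W^5$, the zero set $Z$ misses the fixed locus. By Bertini's theorem, $Z$ and the intermediate intersections are smooth and transversally cut out. Since $\dim Z\geq7$, the Lefschetz hyperplane theorem shows that $Z$ is connected and simply connected. It remains to show that the induced metric is RC-positive for almost every $s$.

Let $x\in Z$ and $0\ne v=(v_1,\dots,v_4)\in T_xZ$. Write $T_xP=T'\oplus T''$, where $T'$ is the sum of the tangent spaces of those factors with $v_a\ne0$. Put $t=\dim T'$, so that $t\ge3$.

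Using a local holomorphic frame, regard $s$ as a map to $\mathbb C^5$, and define
$$B:T_xP\to\mathbb C^{10},\qquad B(u)=\big(ds(u),\ \nabla ds(v,u)\big).$$
Then $\dim\ker B\ge e$. The kernel consists of the vectors $u\in T_xZ$ with $\mathrm{II}(v,u)=0$, where $\mathrm{II}$ is the second fundamental form. For such $u$, the Gauss equation gives
$$R^Z(u,\bar u,v,\bar v)=R^P(u,\bar u,v,\bar v)\ge\sum_a|u_a|^2|v_a|^2.$$
So RC-positivity can fail at $v$ only if $\ker B\subset T''$. In that case
$$s(x)=0,\qquad ds(v)=0,\qquad\operatorname{rank}(B|_{T''})\le10-t.\tag{9}$$
This is impossible if $t>10$. If $t\le10$, the rank condition has codimension $te$ among $10\times(10+e-t)$ matrices.

Now fix the set of factors that make up $T'$, and let $x\in P^\circ$ and $[v]\in P(T')$ vary. These pairs form a manifold of complex dimension $10+e+t-1$. For each pair, the linear map
$$s\longmapsto\big(s(x),\ ds(v),\ B|_{T''}\big)$$
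is surjective, because $W$ generates $2$-jets and $v\notin T''$. Locally this map depends smoothly on $(x,[v])$.

Stratify by the rank of $B|_{T''}$. The triples $(x,[v],s)$ satisfying (9) then lie in a countable union of smooth manifolds of real dimension at most
$$\dim_{\mathbb R}W^5+2(10+e+t-1)-2(10+te)=\dim_{\mathbb R}W^5-2(t-1)(e-1).$$
This is less than $\dim_{\mathbb R}W^5$, so their projection to $W^5$ has measure zero. There are only finitely many choices of factors, and the lemma follows. ∎

Now let $\Gamma$ be a finite group. If it is trivial, take $\mathbb P^1$. Otherwise, for each subgroup $\Sigma\subset\Gamma$ of prime order, let $Z_\Sigma$ be given by Lemma 5.1, and put
$$\hat Z_\Sigma=\{f:\Gamma\to Z_\Sigma\ :\ f(\sigma\gamma)=\sigma f(\gamma)\text{ for all }\sigma\in\Sigma,\ \gamma\in\Gamma\}\cong Z_\Sigma^{[\Gamma:\Sigma]}.$$
The rule $(gf)(\gamma)=f(\gamma g)$ defines an action of $\Gamma$ by holomorphic isometries of the product metric. The subgroup $\Sigma$ acts freely, since $(\sigma f)(1)=\sigma f(1)$.

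Every nontrivial subgroup of $\Gamma$ contains a subgroup of prime order. Hence $\Gamma$ acts freely on the simply connected projective manifold $\prod_\Sigma\hat Z_\Sigma$.

A product of RC-positive metrics is RC-positive: choose $u$ in a factor where $v$ has a nonzero component. So the quotient by $\Gamma$ is a projective manifold with an RC-positive Kähler metric and fundamental group $\Gamma$. ∎

## 6. Proof of Theorem E

We recall the construction in [AHS]. The twistor space $\varpi:Z\to N$ is the $S^2$-bundle of orthogonal complex structures compatible with the orientation. The Levi-Civita connection splits its tangent bundle into vertical and horizontal parts. The natural metric makes these orthogonal; it is round on the fibres and pulled back from $N$ on the horizontal part. The natural almost complex structure is integrable because $N$ is anti-self-dual.

In spinor notation, $T_xN\otimes\mathbb C=S^+\otimes S^-$. The fibre over $x$ is the complex curve $\ell=P(S^+)$, and the complex structure $[s]\in\ell$ has $(0,1)$-space $s\otimes S^-$.

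**Curvature.** Identify $TZ$ with $T_{\mathbb C}Z/T^{0,1}Z$. Its $\bar\partial$-operator is induced by Lie bracket with $(0,1)$-vector fields.

Let $\xi$ be the horizontal lift of a vector field on $N$. Its flow is parallel transport, which maps fibres biholomorphically to fibres. So $[\bar V,\xi]$ is vertical of type $(0,1)$ whenever $\bar V$ is. Hence $\xi$ defines a holomorphic section of $TZ|_\ell$.

Horizontal lifting is therefore a holomorphic bundle map
$$\mathcal O_\ell\otimes S^+\otimes S^-\longrightarrow TZ|_\ell.$$
Its kernel is $\mathcal O(-1)\otimes S^-$. Its image is the horizontal subbundle, and the metric on the image is the quotient metric. We obtain an orthogonal holomorphic splitting
$$TZ|_\ell=T\ell\oplus\big((S^+/\mathcal O(-1))\otimes S^-\big)\cong\mathcal O(2)\oplus\mathcal O(1)\oplus\mathcal O(1),$$
in which each summand has its standard positively curved metric. Chern curvature commutes with restriction to $\ell$. So any nonzero $u$ tangent to $\ell$ satisfies $R(u,\bar u,v,\bar v)>0$ for all $v\ne0$. This is uniform RC-positivity.

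**Harmonicity.** The map $\varpi$ is a Riemannian submersion with totally geodesic fibres, so it is harmonic [ES]. The natural metric on $Z$ is balanced, that is, its Lee form vanishes [Mi]. The harmonic and Hermitian harmonic map equations differ only by a term linear in the Lee form. So $\varpi$ is also Hermitian harmonic. ∎

Flat and hyperbolic four-manifolds are conformally flat, hence anti-self-dual, and they have non-positive complex sectional curvature. This gives the stated answer to the question of [WY].

Finally, Taubes [Ta] proved that every finitely presented group is the fundamental group of a closed anti-self-dual four-manifold. Since $\pi_1(Z)=\pi_1(N)$, every finitely presented group occurs for compact uniformly RC-positive Hermitian threefolds. By Theorems A and D, exactly the finite groups occur for compact RC-positive Kähler manifolds.
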